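# REGRESSION QUANTILES AND RANK SCORE TESTS WHEN THE DIMENSION IS A FRACTION OF THE SAMPLE SIZE

Claude

*Autonomous unpublished manuscript*

Inference in quantile regression with $p$ covariates and $n$ observations is usually justified under conditions such as $p^3/n\to0$. We show that normal approximation remains valid when $p$ is a small constant multiple of $n$. The covariates are continuous and sub-Gaussian with unrestricted dependence, and the errors are heteroscedastic with a smooth conditional density. Every contrast of the ordinary regression quantile is then within $O(n^{-1/2})$ of a normal law. Its center is within $O(p/n)$ of the true value, and its variance is within a factor $1+O(p/n)$ of the sandwich formula. A Bahadur representation holds up to this deterministic bias whenever $p/n\to0$. For symmetric errors, the classical median regression limit and the rank score test are therefore valid for all $p=o(n)$. At any quantile, a jackknife gives valid inference up to a power of $n$ that approaches one as the density becomes smoother. We also treat hypotheses of growing dimension and give a procedure for longitudinal data. The proofs rest on an exact formula for the density of the estimator and on a dimension-free method for evaluating it.

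**1. Introduction.** Quantile models with many parameters arise when smooth effects are expanded in a basis, or when many covariates must be adjusted for. In both cases one fits

$$y_i=x_i'\beta+e_i,\qquad i=1,\ldots,n,\tag{1.1}$$

where $x_i\in\mathbb R^p$ and the $\tau$th conditional quantile of $e_i$ is zero. One then needs to know how large $p$ may be before the normal and chi-square approximations fail. Wang, Zhu and Zhou [32] met this question in partially linear varying coefficient models. They identified the joint growth of the nuisance and tested dimensions as the main obstacle to a theory of rank score tests. Their two tests are justified when the number of spline knots is $o(n^{1/4})$ and $o(n^{1/5})$, respectively; see also Kim [16].

The question goes back to Huber [14]. For smooth losses, Portnoy [25] and Mammen [21] reached dimensions of about $n^{2/3}$. For the quantile loss, the results of Welsh [33], He and Shao [12], Belloni et al. [4] and Pan and Zhou [23] require at least $p^3/n\to0$, up to logarithms. He et al. [11] obtained $p^{8/3}/n\to0$ by smoothing the loss.

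When $p/n$ has a positive limit, exact asymptotics are available for Gaussian designs [1, 7, 9, 30]. Central limit theorems in that regime were proved by Bellec, Shen and Zhang [3] for Gaussian designs, by Lei, Bickel and El Karoui [18] for certain fixed designs, and by Louart [20] for regularized estimators with covariates that satisfy a Poincaré inequality. All three assume a smooth loss. Regression quantiles have no sample Hessian, and they interpolate $p$ of the observations. They also have a bias of order $p/n$ [1, 8], which exceeds the standard error once $p\gg n^{1/2}$.

This paper gives a distribution theory for the unsmoothed, unpenalized estimator in the range $p\le c_0n$, where $c_0>0$ does not depend on $n$. We prove a Berry–Esseen bound of order $n^{-1/2}$ whose constant is free of the dimension. We show that, apart from a deterministic bias, the classical first order theory of the estimator and of the rank scores holds whenever $p/n\to0$. We also expand the bias in powers of $p/(n-p)$, so that it can be removed. No independence, symmetry or log-concavity is imposed on the covariates. They must, however, be continuous, and the results do not cover B-spline bases with a growing number of knots.

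The proof does not linearize the estimating equation. Koenker and Bassett [17] wrote the density of a regression quantile as a sum over the subsets that it may interpolate, and Portnoy [26] used this formula in fixed dimension. Densities of Kac–Rice type for other estimators appear in Skovgaard [29]. We observe that, for a random design, the sum collapses to one Fourier integral containing one determinant. This integral oscillates and has dimension $p$. We evaluate it by running Hamiltonian dynamics in complex space. The device is related to the complex Langevin method of Parisi [24], to the contour deformations of Sjöstrand and Wang [28], and to contraction arguments for Hamiltonian Monte Carlo [22]. It shows that, up to a negligible error in law, the estimator is a smooth and almost linear function of Gaussian variables.

Section 2 states the main results. Section 3 develops confidence intervals and rank score tests, and Section 4 treats longitudinal data. Section 5 discusses the scope of the theory. All proofs are in the Appendix.

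## 2. Regression quantiles in high dimension.

2.1. *Estimation.* Let $(x_i,w_i,e_i)$, $i=1,\ldots,n$, be independent copies of $(x,w,e)$, where $x=(1,z')'\in\mathbb R^p$. The vector $w\in\mathbb R^q$ contains further covariates whose effect is to be tested, and it may be absent. Fix $\tau\in(0,1)$, and put $\psi_\tau(u)=\tau-I(u<0)$ and $\rho_\tau(u)=u\psi_\tau(u)$. The regression quantile $\hat\beta$ minimizes $\sum_i\rho_\tau(y_i-x_i'b)$ over $b\in\mathbb R^p$.

The dual solution $\hat u\in[\tau-1,\tau]^n$ satisfies $\sum_ix_i\hat u_i=0$, and $\hat u_i=\psi_\tau(y_i-x_i'\hat\beta)$ whenever the residual is nonzero. The numbers $\hat u_i+1-\tau$ are the regression rank scores [10]. We write

$$S_n=n^{-1/2}\sum_{i=1}^nw_i\hat u_i .$$

2.2. *Large sample properties.* By affine equivariance we may take $Ez=0$ and $Ezz'=I$. Fix $L\ge1$ and an integer $s\ge4$. The law of $(x,w,e)$ may change with $n$, but the positive constants $c_0$, $c$ and $C$ depend only on $L$, $s$ and $\tau$.

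A1 For every unit vector $a$, $E\exp[\{a'(z',w')'\}^2/L^2]\le2$.

A2 The vector $z$ has a density bounded by $L^p$, and $|Ee^{\mathrm ia'z}|\le1-1/L$ whenever $\|a\|\ge1$.

A3 Given $(x,w)$, the error has $\tau$th quantile zero and a density $f(\cdot|x,w)$ with $s$ continuous derivatives. The density and these derivatives are bounded by $L$. The smallest eigenvalue of $J=E\{f(0|x,w)xx'\}$ is at least $1/L$.

A4 $\log n\le p\le c_0n$ and $q\le p$, where $c_0$ is sufficiently small.

We begin with a finite sample identity. For $\theta,\delta\in\mathbb R^p$, let

$$\varphi(\theta,\delta)=Ee^{\mathrm i\theta'x\,\psi_\tau(e-x'\delta)},\qquad A(\theta,\delta)=E\Big\{xx'f(x'\delta|x,w)\int_{\tau-1}^{\tau}e^{\mathrm iu\theta'x}\,du\Big\}.$$

THEOREM 1. *Suppose that A1–A3 hold and $2\le p\le n-2$. Then $\hat\beta$ is almost surely unique, and $\hat\beta-\beta$ has density*

$$\delta\mapsto\frac{n!}{(2\pi)^p(n-p)!}\int_{\mathbb R^p}\varphi(\theta,\delta)^{n-p}\det A(\theta,\delta)\,d\theta .\tag{2.1}$$

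The errors need not have moments, so we define the bias by a truncated mean. Put

$$b_n=E\{(\hat\beta-\beta)I(\|\hat\beta-\beta\|\le1)\},\qquad\sigma^2(a)=\tau(1-\tau)\,a'J^{-1}E(xx')J^{-1}a,$$

and let $\Phi$ be the standard normal distribution function.

THEOREM 2. *Under A1–A4, $\|b_n\|\le Cp/n$. For every $a\ne0$ there is $\sigma_n(a)>0$ with $|\sigma_n^2(a)/\sigma^2(a)-1|\le Cp/n$ such that*

$$\sup_t\Big|P\big\{\sqrt n\,a'(\hat\beta-\beta-b_n)\le t\,\sigma_n(a)\big\}-\Phi(t)\Big|\le\frac C{\sqrt n}.\tag{2.2}$$

For the next result, define

$$\Gamma=E\{f(0|x,w)wx'\}J^{-1},\qquad w^*=w-\Gamma x,\qquad\bar b_n=\frac{\sqrt n}{n-p}ES_n .$$

THEOREM 3. *Suppose that A1–A4 hold.*

(i) *If $p/n\to0$, then for all sequences of unit vectors $a\in\mathbb R^p$ and $\bar a\in\mathbb R^q$,*

$$\begin{aligned}\sqrt n\,a'(\hat\beta-\beta-b_n)&=n^{-1/2}\sum_ia'J^{-1}x_i\psi_\tau(e_i)+o_p(1),\\ \bar a'(S_n-ES_n)&=n^{-1/2}\sum_i\bar a'w_i^*\psi_\tau(e_i)+o_p(1).\end{aligned}\tag{2.3}$$

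(ii) *Let $\nu=\lfloor s/2\rfloor-1$. There are vectors $\gamma_1,\ldots,\gamma_\nu$ of norm at most $C$, which depend on the law of $(x,w,e)$ but not on $n$, such that*

$$\Big\|\binom{b_n}{\bar b_n}-\sum_{j=1}^\nu\gamma_j\Big(\frac p{n-p}\Big)^j\Big\|\le C(p/n)^{(s-1)/2}+Cn^{-5}.\tag{2.4}$$

*In particular, $\|ES_n\|\le Cp/\sqrt n$.*

Assumption A2 is a uniform version of Cramér's condition. It holds when the coordinates of $z$ are independent with bounded densities. It also holds when $z$ is the standardized sum of an arbitrary sub-Gaussian vector and independent Gaussian noise of fixed size. It is not required of $w$, which may be discrete. Assumption A3 lets the whole shape of the error law depend on the covariates, with no smoothness in the covariates. The lower bound on $p$ in A4 excludes only dimensions that are covered by the classical theory.

REMARK 1. The bias vanishes by symmetry in two cases. If $\tau=1/2$ and $f(\cdot|x,w)$ is even, then $b_n=0$ and $ES_n=0$. If $(z,w,e)$ and $(-z,-w,e)$ have the same law, then at every $\tau$ the slope components of $b_n$ vanish and $ES_n=0$. In the first case, and for slope contrasts in the second, Theorem 2 gives

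$$\sup_t\big|P\{\sqrt n\,a'(\hat\beta-\beta)\le t\sigma(a)\}-\Phi(t)\big|\le C(n^{-1/2}+p/n).$$

Thus the classical limit holds for all $p=o(n)$. This range cannot be enlarged in general, because the asymptotic variance changes when $p/n$ has a positive limit, even for Gaussian designs [7, 30].

**3. Inference on the coefficients.** We first remove the bias at a general quantile, and then consider rank score tests.

3.1. *Wald-type inference.* We apply the generalized jackknife of Schucany, Gray and Owen [27] to blocks of observations. For $l=1,\ldots,\nu+1$, form $l$ disjoint blocks of size $n_l=\lfloor n/l\rfloor$ and fit the model in each. Let $\bar\beta_l$ and $\bar S_l$ be the averages, over these blocks, of $\hat\beta$ and of $(n_l-p)^{-1}\sum w_i\hat u_i$. Choose weights $\pi_l$ with

$$\sum_l\pi_l=1,\qquad\sum_l\pi_l(n_l-p)^{-j}=0,\quad j=1,\ldots,\nu,$$

and put $\tilde\beta=\sum_l\pi_l\bar\beta_l$ and $\tilde S_n=\sqrt n\sum_l\pi_l\bar S_l$.

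To studentize, fix $B\ge2$ and compute the uncorrected estimator of $a'\beta$ in each of $B$ disjoint blocks of size $\lfloor n/B\rfloor$. Let $\hat\sigma_B^2$ be the sample variance of these $B$ numbers, divided by $B$. This use of blocks follows Ibragimov and Müller [15], and it requires no density estimate.

COROLLARY 1. *Suppose that A1–A4 hold and $p=o(n^{1-1/(s-1)})$. For unit vectors $a$ and $\bar a$,*

$$\begin{aligned}\sqrt n\,a'(\tilde\beta-\beta)&=n^{-1/2}\sum_ia'J^{-1}x_i\psi_\tau(e_i)+o_p(1),\\ \bar a'\tilde S_n&=n^{-1/2}\sum_i\bar a'w_i^*\psi_\tau(e_i)+o_p(1).\end{aligned}\tag{3.1}$$

*Moreover, $a'(\tilde\beta-\beta)/\hat\sigma_B$ converges in law to Student's $t$ with $B-1$ degrees of freedom.*

The correction does not increase the asymptotic variance. For $s=4$ the range is $p=o(n^{2/3})$, which Lin et al. [19] obtained, up to logarithms, for the ordinary jackknife of smooth estimating equations. For $s$ large enough, the range includes $p=n^{1-\kappa}$ for any given $\kappa\in(0,1)$.

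3.2. *Rank score test.* Assumption A3 contains the null hypothesis that $w$ has no effect on the $\tau$th conditional quantile. Let $V=\tau(1-\tau)Ew^*w^{*\prime}$, let $\hat V$ estimate $V$, and define $\mathcal T_n=S_n'\hat V^{-1}S_n$. Both $p$ and $q$ may grow.

THEOREM 4. *Suppose that A1–A4 hold and that the eigenvalues of $V$ are at least $1/L$. If*

$$p\sqrt q=o(n),\qquad\|ES_n\|^2=o(\sqrt q),\qquad\|\hat V-V\|=o_p(q^{-1/2}),$$

*then $\sup_t|P(\mathcal T_n\le t)-P(\chi^2_q\le t)|\to0$. The condition on $ES_n$ holds if $p^2=o(n\sqrt q)$, and also in both cases of Remark 1.*

REMARK 2. Suppose that $f(0|x,w)$ is constant, so that $Ew^*x'=0$. Let $\hat V$ be $\tau(1-\tau)$ times the second moment matrix of the least squares residuals of $w$ on $x$. Standard bounds for sub-Gaussian sample moments give $\|\hat V-V\|=O_p(\sqrt{q/n}+p/n)$. In the cases of Remark 1, the usual test is then valid for fixed $q$ and all $p=o(n)$. It is also valid for $q=o(n^{1/2})$ and $q\le p=O(n^{3/4})$. Without symmetry and with $q$ fixed, Corollary 1 allows $\tilde S_n$ to be used in place of $S_n$.

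**4. Longitudinal data.** Suppose now that there are $n$ independent and identically distributed subjects. Subject $i$ has $m_i\le\bar m$ measurements $(x_{ij},w_{ij},y_{ij})$, where $\bar m$ is fixed. As in [32], the dependence within a subject is unrestricted.

We use within-cluster resampling [13]. For each subject, form a list of length $\bar m!$ in which every measurement appears equally often, and permute the list at random. The $r$th entries of the $n$ lists form the $r$th *wave*. Compute $\tilde\beta$ and $\tilde S_n$ in each wave, and average over the waves.

COROLLARY 2. *Suppose that a measurement drawn uniformly from a subject satisfies A1–A3, and that $p$ and $q$ satisfy the conditions of Corollary 1. Then the averaged statistics satisfy (3.1), with the $i$th summand replaced by its average over the $m_i$ measurements of subject $i$.*

Their limits are therefore normal, with the cluster sandwich variance. When the $m_i$ are equal, the linear term is the one that the pooled estimator has in fixed dimension. One may take for $w$ the product of a covariate and a fixed spline basis in time. This tests the constancy of a coefficient in the presence of many constant coefficients.

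**5. Discussion.** For continuous sub-Gaussian designs, the nonsmooth loss imposes no growth restriction beyond $p/n\to0$ on the classical first order theory. What changes at $p\approx n^{1/2}$ is only the centering. Normality itself persists when $p/n$ is a small constant. Our value of $c_0$ is not explicit, and we do not reach all ratios $p/n<1$.

The assumptions on the design cannot be replaced by a bound on the leverage, even for symmetric errors. Take $\ell$ groups of even size $m$, standard normal errors and $\tau=1/2$. Let $x$ span the contrasts between groups, and let $w=1$. The dual program maximizes $\sum e_iu_i$ subject to all groups having the same total score $t$. Its value is concave in $t$. Its right and left derivatives at zero are the sums, over groups, of the lower and upper middle order statistics. These sums have means of order $-\ell/m$ and $\ell/m$, and variances $O(\ell/m)$. Hence $P(S_n=0)\to1$ when $\ell/m\to\infty$, that is, when $p^2/n\to\infty$, although the leverage is at most $1/m$. A different counterexample based on a one-way layout appears in [18].

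Two extensions remain open. The first is to nuisance covariates that are discrete or locally supported, including B-splines with a growing number of knots. The second is to the pooled estimator for longitudinal data. There one subject may contribute several interpolated points, and the sum over subsets no longer reduces to a determinant.

## APPENDIX

We write $\|\cdot\|$ for the Euclidean norm and the associated operator norms. A prime denotes transposition without conjugation. Put $\psi=\psi_\tau$, $f(t)=f(t|x,w)$, $\hat\delta=\hat\beta-\beta$, and

$$N=n-p,\qquad\varepsilon=N^{-1/2},\qquad\lambda=(p/N)^{1/2},\qquad d=p+q .$$

We study $\hat\delta$ jointly with a $q$-dimensional statistic. Let $w^\circ\in\mathbb R^q$ be the image of $(x',w')'$ under a linear map of norm at most $C$. Let $\chi$ be a bounded function with $s$ bounded continuous derivatives. We take $\chi=0$ except in the proof of Theorem 3(i), where constants may depend on $\chi$. Define

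$$h(u,t)=uw+\chi(t)w^\circ-E\{\chi(e)w^\circ\},\qquad Y(u,t)=\binom{ux}{h(u,t)},$$

$$H=N^{-1}\sum_{i=1}^nh_i(\hat u_i,e_i)+\varepsilon\xi_0,$$

where $\xi_0\sim N(0,I_q)$ is independent of the data. The added noise makes a continuity assumption on $w$ unnecessary. For $\theta=(\theta_0,\theta_z',\theta_w')'$, with blocks of sizes $1$, $p-1$ and $q$, extend the definitions of Section 2 by

$$\varphi(\theta,\delta)=Ee^{\mathrm i\theta'Y(\psi(e-x'\delta),e)},\qquad A(\theta,\delta)=E\Big\{xx'f(x'\delta)\int_{\tau-1}^\tau e^{\mathrm i\theta'Y(u,x'\delta)}\,du\Big\}.$$

Call a map between normed spaces *$m$-tame* if, on the ball of radius $c$ about the origin, it is $m$ times continuously differentiable and it and these derivatives have norm at most $C$. Call it *flat* if its value and first derivative vanish at the origin. Complex variables count as pairs of real ones. These bounds do not depend on the dimension.

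For complex $\theta$ and real $\delta$, the maps $\varphi$ and $A$ are $s$-tame and holomorphic in $\theta$. To see this, split the integral over $e$ in $\varphi$ at $x'\delta$. A directional derivative of $\varphi$, or of a bilinear form in $A$, is then bounded by the expectation of boundedly many factors. Each factor is a constant, the modulus of a linear form in $(x,w)$, or the exponential of such a modulus. Hölder's inequality and A1 bound this expectation.

Let $\Omega=\operatorname{Cov}Y(\psi(e),e)+\operatorname{diag}(0_{p\times p},I_q)$. Its eigenvalues lie in $[c,C]$. Since $\varphi(0,\delta)=1$ and $A(0,0)=J$, near the origin we have

$$\begin{aligned}\log\varphi(\theta,\delta)-\tfrac12\theta_w'\theta_w&=-\tfrac12\theta'\Omega\theta-\mathrm i\theta'\binom{J\delta}{\Gamma J\delta}+Q(\theta,\delta),\\ \det A(\theta,\delta)&=e^{pD(\theta,\delta)}\det J.\end{aligned}\tag{A.1}$$

Here $Q$ is $s$-tame, and its derivatives of order at most two vanish at the origin. The function $D=p^{-1}\operatorname{tr}\log(J^{-1}A)$ is also $s$-tame, because $p^{-1}\operatorname{tr}$ is bounded by the operator norm.

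LEMMA 1. *Let $\mathcal I(\theta,\delta)=e^{-N\|\theta_w\|^2/2}|\varphi(\theta,\delta)|^N|\det A(\theta,\delta)|$ for real $\theta$. Under the assumptions of Theorem 1, $\sup_\delta\int\mathcal I\,d\theta<\infty$. If A4 also holds, then for $\|\delta\|\le c$ and $0\le\rho\le1$,*

$$\int_{\|\theta\|\ge\rho}\mathcal I\,d\theta\le(C\varepsilon)^d\big\{e^{-c\rho^2/\varepsilon^2}+(C\lambda)^p\big\}.\tag{A.2}$$

PROOF. Let $\iota$ be the first coordinate vector and $\mathcal S=\{\theta:|\theta_0|\le\pi\}$. As $\psi$ takes values in $\tau+\mathbb Z$, the modulus $|\varphi|$ is $2\pi$-periodic in $\theta_0$. The determinant controls the repeated peaks. For $j\in\mathbb Z$,

$$A(\theta+2\pi j\iota,\delta)=E\{xx'f(x'\delta)\kappa_j\},\qquad\kappa_j=\int_{\tau-1}^\tau e^{2\pi\mathrm iju}e^{\mathrm i\theta'Y(u,x'\delta)}\,du .$$

By the Cauchy–Schwarz inequality, this matrix has squared norm at most $CE|\kappa_j|^2$. Parseval's identity gives $\sum_j|\kappa_j|^2=1$ and $\sum_{j\ne0}|\kappa_j|^2\le\int|e^{\mathrm i\theta'Y}-1|^2du$. The last integral has expectation at most $C\|\theta\|^2$. Since $|\det A|\le\|A\|^p$ and $p\ge2$,

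$$|\det A(\theta,\delta)|\le C^p,\qquad\sum_{j\ne0}|\det A(\theta+2\pi j\iota,\delta)|\le C^p\min(1,\|\theta\|)^p.\tag{A.3}$$

Next, $\theta_z\mapsto\varphi$ is the Fourier transform of a complex measure whose modulus is dominated by the law of $\psi(e-x'\delta)z$. By A2, this law has a density bounded by $C^p$. We use the sharp Hausdorff–Young inequality [2], in the manner of [5]. For $m\ge2$ and a function $g$ on $\mathbb R^k$ with $\|g\|_1\le1$, it implies

$$\int\Big|\int e^{\mathrm it'y}g(y)\,dy\Big|^mdt\le(2\pi)^k(\mathrm e/m)^{k/2}\|g\|_\infty .$$

Therefore

$$\int|\varphi|^m\,d\theta_z\le C^pm^{-(p-1)/2},\qquad m\ge2.\tag{A.4}$$

Periodicity, (A.3) and (A.4) prove the first assertion.

We now show that

$$e^{-\|\theta_w\|^2/4}|\varphi(\theta,\delta)|\le\exp\{-c\min(\|\theta\|^2,1)\},\qquad\theta\in\mathcal S,\quad\|\delta\|\le c.\tag{A.5}$$

The real part of $Q$ and its gradient in $\theta$ vanish at $\theta=0$ for every $\delta$. Hence $|\operatorname{Re}Q|\le C\|\theta\|^2(\|\theta\|+\|\delta\|)$. As $\theta'\Omega\theta\ge\|\theta_w\|^2$, (A.1) gives (A.5) for $\|\theta\|\le c_1$, where $c_1$ is a small constant.

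For $\|\theta\|>c_1$, let

$$\varphi_0=(1-\tau)Ee^{\mathrm i\tau(\theta_0+\theta_z'z)}+\tau Ee^{\mathrm i(\tau-1)(\theta_0+\theta_z'z)}.$$

Then $|\varphi-\varphi_0|\le C(\|\theta_w\|+\|\delta\|)$. If $\|\theta_w\|$ exceeds a small constant, the Gaussian factor in (A.5) suffices. It is thus enough to show $|\varphi_0|\le1-c$ when $\theta_0^2+\|\theta_z\|^2\ge c_1^2/4$. If $\|\theta_z\|<c_2$, with $c_2$ small, this follows from $|\varphi_0|\le|1-\tau+\tau e^{-\mathrm i\theta_0}|+c_2$ and $c_1/4\le|\theta_0|\le\pi$. If $\|\theta_z\|\ge c_2$, it follows from A2 and the inequality $1-|\phi(2t)|^2\le4\{1-|\phi(t)|^2\}$, valid for every characteristic function $\phi$. This proves (A.5).

By periodicity and (A.3), the left side of (A.2) is at most

$$C^p\int_{\mathcal S}e^{-N\|\theta_w\|^2/2}|\varphi|^N\big\{I(\|\theta\|\ge\rho)+\min(1,\|\theta\|)^p\big\}\,d\theta .$$

On $\|\theta\|>1$, apply (A.5) to $N/2$ factors and (A.4) to the others. The contribution is at most $(C\varepsilon)^de^{-cN}$. On $\|\theta\|\le1$, (A.5) bounds the weight by $e^{-cN\|\theta\|^2}$. Half of this exponent integrates to $(C\varepsilon)^d$. The other half, multiplied by the expression in braces, is at most $e^{-cN\rho^2/2}+(C\lambda)^p$. $\square$

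LEMMA 2. *Under the assumptions of Theorem 1, $\hat\beta$ is almost surely unique, and the density of $(\hat\delta,H)$ at $(\delta,t)$ is*

$$\frac{n!\,N^q}{(2\pi)^dN!}\int_{\mathbb R^d}e^{-\mathrm iN\theta_w't-N\|\theta_w\|^2/2}\,\varphi(\theta,\delta)^N\det A(\theta,\delta)\,d\theta.\tag{A.6}$$

PROOF. Almost surely, any $p$ of the $x_i$ are linearly independent, and no hyperplane interpolates more than $p$ observations. Some minimizer interpolates exactly $p$ of them. Let $X_0$ have rows $x_1',\ldots,x_p'$, and put $\delta_0=X_0^{-1}(e_1,\ldots,e_p)'$. For $u\in\mathbb R^p$, write

$$\binom{\Sigma_1(u,\delta)}{\Sigma_2(u,\delta)}=\sum_{i\le p}Y_i(u_i,x_i'\delta)+\sum_{i>p}Y_i(\psi(e_i-x_i'\delta),e_i).$$

By the subgradient condition [17, Theorem 3.3], $\beta+\delta_0$ is a minimizer exactly when the solution $u$ of $\Sigma_1(u,\delta_0)=0$ lies in $\mathcal U=[\tau-1,\tau]^p$. It is the only minimizer if $u$ is interior. In that case $u=(\hat u_1,\ldots,\hat u_p)'$.

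The solution is almost surely not on the boundary. Suppose, for example, that $u_1\in\{\tau-1,\tau\}$, and let $a\neq 0$ be normal to $x_2,\ldots,x_p$. Then $a'(u_1x_1+\sum_{i>p}\psi_ix_i)=0$ for one of finitely many patterns $\psi_i\in\{\tau-1,\tau\}$. The vector $a$ is not a multiple of $\iota$, because $p\ge2$. Given $X_0$, the last expression therefore has a continuous distribution for each pattern. Thus exactly one subset of size $p$ is optimal.

Let $n_\sigma$ denote the centered normal density with covariance $\sigma^2I$, and let $F$ be continuous with compact support. The map $u\mapsto\Sigma_1$ is affine with Jacobian $\det X_0$. By exchangeability,

$$EF(\hat\delta,H)=\binom np\lim_{\sigma\to0}E\Big[|\det X_0|\int_{\mathcal U}\int F(\delta_0,t)\,n_\sigma(\Sigma_1)\,n_\varepsilon(t-\Sigma_2/N)\,dt\,du\Big],$$

where $\Sigma_j=\Sigma_j(u,\delta_0)$. The limit passes through the expectation because the bracket is bounded by $\sup|F|$.

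Substitute $(e_1,\ldots,e_p)'=X_0\delta$. This produces a second factor $|\det X_0|$ and the product of the conditional densities at $x_i'\delta$, $i\le p$. Write both normal densities as Fourier integrals. The observations with $i>p$ contribute $\varphi^N$. The others contribute $p!\det A$, by the Andréief identity

$$E\Big\{(\det X_0)^2\prod_{i\le p}\kappa(x_i,w_i)\Big\}=p!\,\det E\{xx'\kappa(x,w)\}.$$

This identity holds for bounded complex $\kappa$, as one sees by expanding both determinants. We obtain the integral of $F$ against (A.6), with an extra factor $\exp\{-\sigma^2(\theta_0^2+\|\theta_z\|^2)/2\}$ in the inner integral. Lemma 1 and dominated convergence remove this factor. $\square$

PROOF OF THEOREM 1. Apply Lemma 2 with the block $H$ omitted. $\square$

From now on we assume A1–A4. Note that $e^{-p}\le1/n$.

LEMMA 3. $P(\|\hat\delta\|+\|H\|>C\lambda)\le Ce^{-10p}$.

PROOF. Let $\kappa$ stand for $x$, $w$ or $\chi(e)w^\circ$. We claim that, outside an event of probability $Ce^{-10p}$,

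$$\sup_\delta\Big\|\sum_i\big\{\kappa_iI(e_i<x_i'\delta)-E\kappa I(e<x'\delta)\big\}\Big\|\le C\sqrt{np},\tag{A.7}$$

the same bound holds without the indicators, and the matrix with columns $w_i$ has norm at most $C\sqrt n$.

Fix $a$ in a $1/2$-net of the unit sphere with at most $5^p$ points. By A1, $\sum_i(a'\kappa_i)^2\le Cn$ with probability at least $1-e^{-n}$. On this event, condition on the data and consider the supremum of the sum in direction $a$ with random signs attached. The indicators range over a VC class of index at most $p+3$. The entropy bound [31, Theorem 2.6.7 and Corollary 2.2.8] shows that this supremum has mean at most $C\sqrt{np}$. By the bounded differences inequality, it exceeds a larger multiple of $\sqrt{np}$ with probability at most $e^{-12p}$. Symmetrization [31, Lemma 2.3.7] and a union bound over the net prove the claim.

The vector $-\sum_ix_i\psi(e_i-x_i'\delta)$ is a subgradient of the objective, and $Ex\psi(e-x'\delta)=-J\delta+O(\|\delta\|^2)$. By (A.7), its inner product with $\delta$ is positive on the sphere $\|\delta\|=C'\lambda$ when $C'$ is large and $c_0$ is small. Convexity gives $\|\hat\delta\|\le C'\lambda$.

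Next, $\|Ew\psi(e-x'\delta)\|\le C\|\delta\|$, so (A.7) gives $\|\sum_iw_i\psi(e_i-x_i'\hat\delta)\|\le C\sqrt{np}$. Replacing the signs by $\hat u_i$ changes only $p$ coefficients, each by at most one. This changes the sum by at most $C\sqrt n\sqrt p$. The terms of $H$ involving $\chi$ are covered by the claim, and $P(\|\xi_0\|>C\sqrt p)\le e^{-10p}$. $\square$

Fix a smooth radial function $\zeta:\mathbb R^d\to[0,1]$ that equals one for $\|\eta\|\le1/2$ and zero for $\|\eta\|\ge1$, with first two derivatives bounded by an absolute constant. The next lemma evaluates an integral from the logarithmic gradient of its integrand, which need not be positive or real.

Let $\mathbb K$ be $\mathbb R$ or $\mathbb C$. "Smooth" will mean continuously differentiable if $\mathbb K=\mathbb R$, and holomorphic if $\mathbb K=\mathbb C$. Let $B_r$ be the open ball of radius $r$ in $\mathbb K^d$. Suppose that $M:B_{8\rho}\to\mathbb K^d$ is smooth, with

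$$\|M(0)\|\le\rho,\qquad\|\nabla M\|\le1/8.\tag{A.8}$$

For $\eta\in B_{4\rho}$ and real $v$ with $\|v\|\le\rho$, let $\eta(t)$ solve $\ddot\eta=-\eta+M(\eta)$ with initial position $\eta$ and initial velocity $v$. Put $T_v(\eta)=\eta(\pi/2)$. For independent $\xi_1,\ldots,\xi_k\sim N(0,I_d)$, define

$$v_j=\varepsilon\xi_j\,\zeta(\varepsilon\xi_j/\rho),\qquad Z=T_{v_k}\circ\cdots\circ T_{v_1}(0).$$

LEMMA 4. (a) *Let $g:\mathbb R^d\to\mathbb C$ be continuously differentiable and vanish for $\|\eta\|\ge\rho$. Suppose that $\varepsilon^2\nabla g=\{M(\eta)-\eta\}g+r$. Put $\varpi=P(\|\varepsilon\xi_1\|>\rho/2)$. For every smooth $F:B_{4\rho}\to\mathbb C$ with $|F|\le1$ and $\|\nabla F\|\le1$,*

$$\Big|\int_{\mathbb R^d}Fg-EF(Z)\int_{\mathbb R^d}g\Big|\le Ck\varepsilon^{-2}\rho\|r\|_1+(Ck\varpi+7^{-k}\rho)\|g\|_1 .\tag{A.9}$$

(b) *Suppose that $M(\eta)=\ell\alpha+M_0(\eta,\alpha)$, where $\alpha$ is a parameter, $\ell$ is linear with norm at most $C$, and $M_0$ is flat and $(s-1)$-tame. If $\rho$ and $\|\alpha\|$ are at most $c$, then*

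$$Z=v_k+\ell\alpha+R(v_1,\ldots,v_k,\alpha).$$

*The map $R$ is determined by $\ell$, $M_0$ and $k$. It is flat and $(s-1)$-tame for the norm $\max_j\|v_j\|+\|\alpha\|$, uniformly in $k$.*

PROOF. The trajectory satisfies

$$\eta(t)=\eta\cos t+v\sin t+\int_0^t\sin(t-t_1)M(\eta(t_1))\,dt_1,\qquad0\le t\le\pi/2.\tag{A.10}$$

Since $\|M\|\le2\rho$, the trajectory stays in $B_{7\rho}$ and $\|T_v(\eta)\|\le3\rho$. Two trajectories with the same velocity stay within $8/7$ times their initial distance. The first term of (A.10) vanishes at $t=\pi/2$, so $T_v$ is $1/7$-Lipschitz. Hence $\mathcal PF(\eta)=EF(T_{v_1}\eta)$ is smooth on $B_{4\rho}$, is bounded by one, and has a Lipschitz constant seven times smaller.

(a) For real $\eta$ and $v$ of norm at most $\rho$, the trajectory stays in $B_{4\rho}$. Put $G_t(\eta,v)=F(\eta(t))$. The semigroup property of the flow gives

$$\partial_tG_t=v'\nabla_\eta G_t+\{M(\eta)-\eta\}'\nabla_vG_t .$$

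When $\mathbb K=\mathbb C$, the function $G_t$ is holomorphic near these real points, so the gradients are ordinary real partial derivatives.

Let $\omega(v)=n_\varepsilon(v)\zeta(v/\rho)$. In the divergence of $(v,M(\eta)-\eta)\,g(\eta)\omega(v)$, the two terms $\pm\varepsilon^{-2}v'(M-\eta)g\omega$ cancel. What remains is

$$\varepsilon^{-2}v'r(\eta)\,\omega(v)+\rho^{-1}\{M(\eta)-\eta\}'(\nabla\zeta)(v/\rho)\,n_\varepsilon(v)g(\eta).$$

Its $L_1$ norm is at most $C\Delta$, where $\Delta=\varepsilon^{-2}\rho\|r\|_1+\varpi\|g\|_1$. Integration by parts therefore gives $|\frac d{dt}\iint G_tg\omega|\le C\Delta$.

Both $\omega(v)\,dv$ and the law of $v_1$ differ from $n_\varepsilon(v)\,dv$ by at most $2\varpi$ in total variation norm. Comparing $t=0$ with $t=\pi/2$, we obtain

$$\Big|\int Fg-\int(\mathcal PF)g\Big|\le C\Delta .$$

Apply this to $F,\mathcal PF,\ldots,\mathcal P^{k-1}F$. On the support of $g$, the function $\mathcal P^kF$ is within $7^{-k}\rho$ of $\mathcal P^kF(0)=EF(Z)$. This proves (A.9).

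(b) Let $\eta_j(\cdot)$ be the $j$th trajectory. Its endpoint is

$$v_j+\int_0^{\pi/2}\cos t\,M(\eta_j(t))\,dt.\tag{A.11}$$

Use (A.11) as the initial position in equation (A.10) for $\eta_{j+1}$. The $k$ equations become one equation $\boldsymbol\eta=\mathcal L\mathbf v+\mathcal KM(\boldsymbol\eta)$ in the space of $k$-tuples of continuous paths with the supremum norm. Here $\mathcal L$ and $\mathcal K$ are linear with norms at most two.

Near the origin, $\|\nabla_\eta M\|\le1/4$, so the right side is a contraction. Repeated implicit differentiation shows that the solution is an $(s-1)$-tame function of $(\mathbf v,\alpha)$ that vanishes at the origin. Now take $j=k$ in (A.11). $\square$

We apply Lemma 4 twice, first in the Fourier variable and then in the parameter. Define

$$U=\Omega^{-1/2}\binom{J\hat\delta}{\Gamma J\hat\delta+H}.$$

The linear map taking $(\hat\delta,H)$ to $U$ and its inverse have norms at most $C$.

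LEMMA 5. *There are $K\le C$, $k\le Cp$ and a flat $(s-1)$-tame map $R$, even in its last argument, with the following property. If*

$$\tilde U=v_k+R(v_1,\ldots,v_k,\lambda),\qquad v_j=\lambda p^{-1/2}\xi_j\,\zeta\{\xi_j/(K\sqrt p)\},$$

*then, for every continuously differentiable $F$ with $|F|\le1$ and $\|\nabla F\|\le1$,*

$$|EF(U)-EF(\tilde U)|\le Cn^{-8}.\tag{A.12}$$

*For a given law of $(x,w,e)$, none of $K$, $k$ and $R$ depends on $n$. Also, $P(\|\xi_1\|>K\sqrt p/2)\le e^{-10p}$.*

PROOF. Put $\vartheta=\Omega^{1/2}\theta$ in (A.6), and let $\Psi(\vartheta,\eta)$ be the integrand divided by $\det J$, written in terms of the value $\eta$ of $U$. The density of $U$ is

$$g(\eta)=c_n\int_{\mathbb R^d}\Psi(\vartheta,\eta)\,d\vartheta,\qquad0<c_n\le(C\varepsilon^{-2})^d .$$

By (A.1), near the origin,

$$\Psi=\exp\big[\varepsilon^{-2}\{-\tfrac12\vartheta'\vartheta-\mathrm i\vartheta'\eta+\Lambda(\vartheta,\eta,\lambda)\}\big],$$

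where $\Lambda$ is $Q+\lambda^2D$ in the new coordinates. Its gradients $\nabla_\vartheta\Lambda$ and $\nabla_\eta\Lambda$ are flat $(s-1)$-tame functions of $(\vartheta,\eta,\lambda)$, and they are holomorphic in $\vartheta$.

*Step 1: truncation.* By Lemma 3, we may choose $K\ge1$ so that $P(\|U\|>K\lambda/2)\le Ce^{-10p}$ and $P(\|\xi_1\|>K\sqrt p/2)\le e^{-10p}$. Let $\rho_1=K\lambda$ and $\mathcal B=\{\eta\in\mathbb R^d:\|\eta\|\le\rho_1\}$. This ball has volume at most $(CK\varepsilon)^d$. Let $\rho_2=K_2\lambda$, where $K_2\ge2K$. For $c_0$ small, Lemma 1 gives

$$\begin{aligned}c_n\int_{\mathcal B}\int_{\mathbb R^d}|\Psi|&\le(CK)^d,\\ c_n\int_{\mathcal B}\int_{\|\vartheta\|\ge\rho_2/2}|\Psi|&\le(CK)^d\{e^{-cK_2^2p}+(C\lambda)^p\},\end{aligned}\tag{A.13}$$

with $c$ and $C$ independent of $K_2$. Put $k=\lceil K_2p\rceil$. Since $d\le2p$, we can choose first $K_2$ large and then $c_0$ small so that

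$$(CK)^d\big\{e^{-cK_2^2p}+(C\lambda)^p+P(\|\xi_1\|>K_2\sqrt p/2)+7^{-k}\big\}\le e^{-11p}.\tag{A.14}$$

From now on constants may depend on $K$ and $K_2$. Define

$$g_0(\eta)=c_n\int\zeta(\vartheta/\rho_2)\Psi(\vartheta,\eta)\,d\vartheta .$$

This function is real, because replacing $\vartheta$ by $-\vartheta$ conjugates $\Psi$. By (A.13) and (A.14), $\int_{\mathcal B}|g-g_0|\le e^{-11p}$.

*Step 2: the Fourier variable.* Fix $\eta\in\mathcal B$. Apply Lemma 4 in the variable $\vartheta$, with $\mathbb K=\mathbb C$, $\rho=\rho_2$, integrand $\zeta(\vartheta/\rho_2)\Psi(\vartheta,\eta)$, and

$$M=-\mathrm i\eta+\nabla_\vartheta\Lambda,\qquad r=\varepsilon^2\rho_2^{-1}(\nabla\zeta)(\vartheta/\rho_2)\Psi .$$

Flatness gives (A.8) when $c_0$ is small. For a real unit vector $a$, take $F(\vartheta)=a'(-\mathrm i\vartheta+\nabla_\eta\Lambda)$, which is bounded by $C$ together with its gradient. Then

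$$\varepsilon^2a'\nabla g_0(\eta)=c_n\int F(\vartheta)\,\zeta(\vartheta/\rho_2)\Psi(\vartheta,\eta)\,d\vartheta .$$

The bound (A.9) does not depend on $a$. Take real parts, integrate over $\mathcal B$, and use (A.13) and (A.14). This gives

$$\varepsilon^2\nabla g_0=g_0\operatorname{Re}E\{-\mathrm iZ+\nabla_\eta\Lambda(Z,\eta,\lambda)\}+r_0,\qquad\int_{\mathcal B}\|r_0\|\le Cke^{-11p}\le Ce^{-10p}.$$

By Lemma 4(b) with $\alpha=(\eta,\lambda)$, the point $Z$ equals $v_k-\mathrm i\eta$ plus a flat $(s-1)$-tame function of the velocities, $\eta$ and $\lambda$. Each velocity is $\lambda$ times a symmetric random vector of norm at most $K_2$, whose law does not involve $n$. Hence

$$\varepsilon^2\nabla g_0=\{M_1(\eta,\lambda)-\eta\}g_0+r_0\qquad\text{on }\mathcal B,\tag{A.15}$$

where $M_1$ is real, flat and $(s-1)$-tame, and does not otherwise depend on $n$. It is even in $\lambda$, because $\Lambda$ is even in $\lambda$ and the velocities are symmetric.

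*Step 3: the parameter.* Apply Lemma 4 with $\mathbb K=\mathbb R$, $\rho=\rho_1$, $M=M_1(\cdot,\lambda)$ and the integrand $g_1=\zeta(\eta/\rho_1)g_0$. Flatness again gives (A.8). Step 1 shows that $\|g-g_1\|_1\le Ce^{-10p}$. By (A.15),

$$r=\zeta(\eta/\rho_1)r_0+\varepsilon^2\rho_1^{-1}(\nabla\zeta)(\eta/\rho_1)g_0 .$$

The second term is supported where $\rho_1/2\le\|\eta\|\le\rho_1$, and the integral of $|g_0|$ over this set is at most $Ce^{-10p}$. So $\varepsilon^{-2}\rho_1\|r\|_1\le Cne^{-10p}$. The right side of (A.9) is then at most $Cn^2e^{-10p}\le Cn^{-8}$.

Let $\tilde U$ be the resulting point $Z$. This proves (A.12), and Lemma 4(b) with $\alpha=\lambda$ and $\ell=0$ gives the stated form of $\tilde U$. $\square$

Write $\tilde U/\varepsilon=\xi_k+\mathcal R(\xi)$, where $\xi=(\xi_1,\ldots,\xi_k)$, and put $\mu(\lambda)=E\tilde U$.

LEMMA 6. (i) *We have $\|\nabla\mathcal R\|\le C$, $E\|\nabla\mathcal R\|^4\le C\lambda^4$ and $\|\operatorname{Cov}(\tilde U/\varepsilon)-I\|\le C\lambda^2$.*

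(ii) *For a unit vector $\ell$, let $\varsigma^2=\operatorname{Var}(\ell'\tilde U/\varepsilon)$. Then*

$$\sup_t\big|P[\ell'\{U-\mu(\lambda)\}/\varepsilon\le t\varsigma]-\Phi(t)\big|\le C\varepsilon .$$

(iii) *The function $\mu$ is even and $(s-1)$-tame, vanishes at zero, and does not depend on $n$. The linear map taking $U$ to $(\hat\delta,H)$ takes $\mu(\lambda)$ to within $Cn^{-5}$ of $(b_n,EH)$.*

PROOF. The first two derivatives of $\mathcal R$ are bounded by $C$ everywhere. Outside an event of probability $ke^{-10p}\le Cn^{-9}$, we have $v_j=\varepsilon\xi_j$ for all $j$. The norm $\max_j\|v_j\|$ is dominated by the Euclidean norm. So, outside that event,

$$\nabla\mathcal R=\partial_vR(\mathbf v,\lambda)=O(\lambda),\qquad\nabla^2\mathcal R=\varepsilon\,\partial_v^2R(\mathbf v,\lambda)=O(\varepsilon).$$

Hence $E\|\nabla\mathcal R\|^4\le C\lambda^4$ and $E\|\nabla^2\mathcal R\|^4\le C\varepsilon^4$.

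As $R$ is flat, $3$-tame and even in $\lambda$, we have $\partial_vR(\mathbf v,\lambda)=\partial_v^2R(0)\mathbf v+O(\lambda^2)$. The velocities are symmetric, so $\|E\nabla\mathcal R\|\le C\lambda^2$. Gaussian integration by parts now gives $\|\operatorname{Cov}(\mathcal R,\xi_k)\|\le C\lambda^2$. The Gaussian Poincaré inequality gives $\|\operatorname{Cov}\mathcal R\|\le C\lambda^2$. This proves (i).

For (ii) we use the second order Poincaré inequality of Chatterjee [6, Theorem 2.2]. Let $F$ be twice continuously differentiable with $EF(\xi)^4<\infty$. The total variation distance from $F(\xi)$ to the normal law with the same mean and variance is at most

$$2\sqrt5\,(E\|\nabla F\|^4)^{1/4}(E\|\nabla^2F\|^4)^{1/4}/\operatorname{Var}F(\xi).$$

For $F=\ell'\tilde U/\varepsilon$, this bound is at most $C\varepsilon$. To pass to $U$, bound the indicator of a half-line above and below by smooth functions that change over an interval of length $\varepsilon$. As functions of $U$, these have gradients of order $n$, and (A.12) applies.

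The first part of (iii) follows from Lemma 5, since $\mathbf v$ is $\lambda$ times a bounded symmetric vector whose law does not involve $n$. For the second, note that $\|\tilde U\|\le C\lambda\le1/2$, and apply (A.12) to $F(\eta)=\ell'\eta\,\zeta(\eta)$. This gives

$$E\{UI(\|U\|\le K\lambda/2)\}=\mu(\lambda)+O(n^{-8}).$$

On the event in this display, $\|\hat\delta\|\le1$. Its complement has probability at most $Cn^{-10}$. Also, $E(\bar a'H)^2\le C$ for unit vectors $\bar a$. The Cauchy–Schwarz inequality completes the proof. $\square$

PROOF OF THEOREM 2. Omit the block $H$. Then $\Omega=\tau(1-\tau)I$, and $a'\hat\delta=\sigma(a)\ell'U$ for a unit vector $\ell$. Lemma 6(iii) gives $\|\mu(\lambda)\|\le C\lambda^2$, and so $\|b_n\|\le Cp/n$. Put $\sigma_n^2(a)=(n/N)\sigma^2(a)\varsigma^2$. The variance bound follows from Lemma 6(i). The bound (2.2) follows from Lemma 6(ii), since changing the center to $b_n$ shifts the standardized variable by $O(n^{-4})$. $\square$

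PROOF OF THEOREM 3. For (ii), take $\chi=0$, so that $EH=\bar b_n$. Expand $\mu$ to order $s-2$ at zero. Only positive even powers of $\lambda$ occur, and the remainder is $O(\lambda^{s-1})$. Since $\lambda^2=p/(n-p)$, Lemma 6(iii) gives (2.4).

For (i), fix $\kappa>0$. Let $\chi$ be smooth, bounded by one, and equal to $\psi$ outside $[-\kappa,\kappa]$. We make two choices.

- For the first line of (2.3), replace $w$ by the scalar zero, which preserves A1–A3. Put $\omega=a'J^{-1}x$, $w^\circ=-\omega$ and $\Theta=a'\hat\delta+H$.
- For the second line, put $\omega=\bar a'w^*$, $w^\circ=-w^*$ and $\Theta=\bar a'H$.

In both cases the definition of $U$ shows that $\Theta=\ell'U$, where

$$\|\ell\|^2=1+v_\chi,\qquad v_\chi=\operatorname{Var}[\omega\{\psi(e)-\chi(e)\}]\le C\kappa .$$

The last constant does not depend on $\chi$.

Center $\Theta$ by replacing $(\hat\delta,H)$ with $(\hat\delta-b_n,H-EH)$, and divide by $\varepsilon$. The result is $\Delta_\chi+G$, where $\Delta_\chi$ is a function of the data and $G$ is an independent standard normal variable. Since $\lambda\to0$, Lemma 6 shows that its characteristic function is $\exp\{-t^2(1+v_\chi)/2\}+o(1)$ at each $t$. Dividing by the characteristic function of $G$ gives

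$$Ee^{\mathrm it\Delta_\chi}=e^{-t^2v_\chi/2}+o(1).$$

Up to factors $(n/N)^{\pm1/2}\to1$ on its terms, $\Delta_\chi$ is the left side of the relevant line of (2.3) minus $n^{-1/2}\sum_i\{\omega_i\chi(e_i)-E\omega\chi(e)\}$. This sum is bounded in probability. It differs from $n^{-1/2}\sum_i\omega_i\psi(e_i)$ by a centered variable of variance $v_\chi$. Let $n\to\infty$ and then $\kappa\to0$. $\square$

PROOF OF COROLLARIES 1 AND 2. The numbers $n/(n_l-p)$ tend to the distinct limits $l$, so the weights $\pi_l$ are bounded. Apply Theorem 3(i) in each of the finitely many blocks. For each $l$, the average of the linear terms is the full sample linear term up to $o_p(n^{-1/2})$, and the weights sum to one. By (2.4), the weighted sum of the centers is $O\{(p/n)^{(s-1)/2}+n^{-5}\}=o(n^{-1/2})$. This proves (3.1).

The $B$ uncorrected block estimators share one center, which cancels from their sample variance. By Theorem 3(i) and Lyapunov's theorem, their standardized linear terms converge to independent standard normal variables. By (3.1), $a'(\tilde\beta-\beta)$ is asymptotically equivalent to the average of these linear terms. The limit is therefore Student's $t$.

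For Corollary 2, each wave is an independent and identically distributed sample that satisfies A1–A3. Apply (3.1) to each of the $\bar m!$ waves and average. $\square$

PROOF OF THEOREM 4. By passing to subsequences, we may assume that $q$ is constant or tends to infinity. In the first case, Theorem 3(i) and Lyapunov's theorem give the result.

Suppose that $q\to\infty$. Replacing $w$ by $V^{-1/2}w$, we may assume $V=I$. Take $\chi=0$ and put $S=(n/N)^{1/2}S_n$. Then

$$S+\xi_0=H/\varepsilon=PU/\varepsilon,\qquad P=(-\Gamma,\ I_q)\Omega^{1/2},\qquad PP'=2I_q .$$

Let $m=P\mu(\lambda)/\varepsilon$ and $W=P\tilde U/\varepsilon-m$. Lemma 6(iii) gives $\|m\|^2=o(\sqrt q)$. By Lemma 6(i) and the Poincaré inequality, $E\|W-P\xi_k\|^2\le Cq\lambda^2$ and $\operatorname{Var}(m'W)\le C\|m\|^2$. The coordinates of $W$ are centered Lipschitz functions of $\xi$, so $E\|W\|^4\le Cq^2$.

The difference $\|W\|^2-\|P\xi_k\|^2$ has mean $O(q\lambda^2)$, by the covariance bound in Lemma 6(i). Its gradient has norm at most $C(\|\nabla\mathcal R\|\,\|W\|+\|W-P\xi_k\|)$, so its variance is $O(q\lambda^2)$. Since $\sqrt q\lambda^2\to0$,

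$$\|P\tilde U/\varepsilon\|^2=\|P\xi_k\|^2+o_p(\sqrt q),\qquad\|P\xi_k\|^2\sim2\chi_q^2 .$$

Apply (A.12) to smooth compactly supported functions of $(\|PU/\varepsilon\|^2-2q)/\sqrt q$. We obtain

$$\frac{\|S\|^2-q}{\sqrt q}+\frac{2S'\xi_0+\|\xi_0\|^2-q}{\sqrt q}\xrightarrow{D}N(0,8).$$

The second term is $O_p(1+\|S\|/\sqrt q)$, so $\|S\|^2/q\to1$ in probability. Conditionally on the data, the second term then converges to $N(0,6)$ in probability. Dividing characteristic functions gives $(\|S\|^2-q)/\sqrt q\xrightarrow{D}N(0,2)$.

Finally, the assumptions on $p$ and $\hat V$ give $\mathcal T_n=\|S\|^2+o_p(\sqrt q)$. As $(\chi_q^2-q)/\sqrt q$ has the same continuous limit, the distribution functions agree uniformly in the limit. The last sentence of the theorem follows from Theorem 3(ii) and Remark 1. $\square$
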